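\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\renewcommand{\labelenumi}{\roman{enumi})}
\newcommand{\lm}{\longrightarrow}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\ox}{\mathcal{O}_X}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calm}{\mathcal{M}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\send}{\mathcal{E}\mathit{nd}}
\newcommand{\mo}{\text{-}\mathsf{mod}}
\DeclareMathOperator{\Hom}{Hom}
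\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\gr}{\mathsf{gr}}
\DeclareMathOperator{\qgr}{\mathsf{qgr}}

\begin{document}

\begin{center}
\LARGE \textbf{Rouquier dimension and globally $F$-regular weighted varieties}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Orlov conjectured that the derived category of a smooth quasi-projective variety of dimension $n$ has Rouquier dimension $n$. This holds if there is an $n$-hereditary tilting bundle, a condition which Chan related to positivity of the anti-canonical divisor by splitting the structure sheaf off an endomorphism order. We use Frobenius splitting to prove Orlov's conjecture for all globally $F$-regular varieties, including singular and weighted ones. This covers flag and Schubert varieties in every positive characteristic, and almost all reductions modulo $p$ of any Fano variety. We also show that the singularity category of a strongly $F$-regular affine algebra of dimension $d\geq 2$ has dimension at most $d-2$, and that in positive characteristic, the derived category of any reduced hypersurface in $\PP^{n+1}$ has dimension $n$ or $n+1$.
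\end{abstract}

The ground field $k$ is algebraically closed and, unless we say otherwise, has characteristic $p>0$.

\section{Introduction} \label{sintro}

Global dimension measures how far the modules over an algebra are from being projective, but it is not preserved by derived equivalence. Rouquier \cite{R} found an intrinsic substitute. The \emph{dimension} of a triangulated category is the least number of cones needed to build every object from a single generator, when sums, shifts and summands are free. For a smooth quasi-projective variety $X$ of dimension $n$, he showed that $n \leq \dim D^b_c(X) \leq 2n$. Orlov proved that the lower bound is attained for curves, and proposed the following \cite{O}.

\begin{conj} \label{corlov}
If $X$ is a smooth quasi-projective variety, then $\dim D^b_c(X) = \dim X$.
\end{conj}

The known cases mostly rest on an explicit description of the derived category. Rouquier treated affine varieties, projective spaces, quadrics and Grassmannians, and Olander \cite{Ol} quasi-affine varieties. The conjecture has also been verified for del Pezzo surfaces \cite{BF}, certain products of Fermat hypersurfaces \cite{BFK2}, some blowups of projective spaces \cite{P} and examples coming from mirror symmetry \cite{BC}. The toric case was settled by Favero-Huang \cite{FH} and Hanlon-Hicks-Lazarev \cite{HHL}, using the summands of toric Frobenius pushforwards as suggested by Bondal.

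One way to prove the conjecture for $X$ is to find a tilting bundle $\calt$ whose endomorphism algebra has global dimension $n$ \cite{BF}. These are the \emph{$n$-hereditary} tilting bundles studied by Chan \cite{Ch} on weighted projective varieties $(X,\Delta)$. He observed that the trace splits $\ox$ off the order $\send\, \calt$, so vanishing statements for this order descend to $\ox$. He deduced that for surfaces, $-(K_X+\Delta)$ must be nef, and was led to regard the existence of such bundles as a property of almost Fano varieties. In the non-weighted case, Tomonaga \cite{T} has since shown that being almost Fano is necessary in all dimensions and sufficient for surfaces. However, many Fano varieties have no tilting bundle at all.

Our aim is to show that in positive characteristic, Frobenius splitting bounds the Rouquier dimension without any tilting bundle on $X$. The positivity we need is \emph{global $F$-regularity} (Definition~\ref{dgfr}), which Schwede and Smith \cite{SS} showed to be the characteristic $p$ counterpart of the log Fano condition. As in \cite{Ch}, sheaves on a weighted variety are modules over an order $A$, and $A = \ox$ when $\Delta = 0$.

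\begin{thm} \label{tintro}
\emph{(Theorem~\ref{tmain})} Let $(X,\Delta)$ be a globally $F$-regular weighted quasi-projective variety with associated order $A$. Then $\dim D^b_c(A) = \dim X$. In particular, Conjecture~\ref{corlov} holds for all globally $F$-regular quasi-projective varieties, even without the smoothness hypothesis.
\end{thm}

The theorem applies to the following varieties (see Section~\ref{sfano}).
\begin{enumerate}
\item All flag varieties $G/P$ and their Schubert varieties, for every $p$.
\item Almost all reductions modulo $p$ of any complex Fano variety, and more generally of any log Fano variety or almost Fano weighted projective variety.
\item All affine varieties with strongly $F$-regular singularities.
\end{enumerate}
When $\Delta=0$, our generator is $\bigoplus_{i=0}^n F^e_*\call^{-i}$, where $\call$ is very ample and $F^e$ is a suitable power of Frobenius. That high Frobenius pushforwards generate was proved in great generality by Ballard-Iyengar-Lank-Mukhopadhyay-Pollitz \cite{BILMP}. The point here is that they do so with only $n$ cones.

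Here is the idea. A finite map $X \lm \PP^n$ lets us pull back Beilinson's $n$-hereditary tilting bundle, but loses information along a ramification divisor $D$. We show that $A$ splits off the Frobenius pushforward of an endomorphism order, and that the splitting, unlike the trace in \cite[Corollary~4.5]{Ch}, can be chosen to tolerate poles along $D$. This recovers what was lost. We measure the loss with the Noether different, which Iyengar and Takahashi \cite{IT} used to construct strong generators. Absorbing a discriminant by a high power of Frobenius is a familiar device in the tight closure theory of Hochster and Huneke.

The method also applies to the singularity category $D_{sg}(R)$ of a ring $R$. The upper bounds for its dimension in \cite{BFK1} and \cite{DT} involve invariants such as the Loewy length of the Tjurina algebra. Ours involve only the Krull dimension.

\begin{thm} \label{tintrosg}
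Let $R$ be a finitely generated commutative $k$-algebra.
\begin{enumerate}
\item \emph{(Theorem~\ref{tsg})} If $R$ is a strongly $F$-regular domain of dimension at least 2, then $\dim D_{sg}(R) \leq \dim R - 2$.
\item \emph{(Theorem~\ref{thyp})} If $R$ is the coordinate ring of a reduced hypersurface in affine space, then $\dim D_{sg}(R) \leq \dim R$.
\end{enumerate}
\end{thm}

Finally, by splitting Frobenius on the ambient space, we can say something about varieties which are Calabi-Yau or of general type. To our knowledge, the best previous bound valid for all smooth hypersurfaces was Rouquier's $2n$.

\begin{thm} \label{tintrohyp}
\emph{(Theorem~\ref{thyp})} If $X \subset \PP^{n+1}$ is a reduced hypersurface of any degree, then $n \leq \dim D^b_c(X) \leq n+1$.
\end{thm}

We do not prove Conjecture~\ref{corlov} in full. In particular, we do not decide between the two values in Theorem~\ref{tintrohyp}, and we obtain nothing in characteristic zero, because the ranks of our generators grow with $p$.

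\vspace{2mm}
\noindent
\textbf{Notation:} Varieties are integral and quasi-projective. We write $q=p^e$ for a power of $p$ and $F^e$ for the $e$-th power of the absolute Frobenius, which is a finite morphism. For a coherent sheaf of algebras $A$, the category of coherent left $A$-modules is $A\mo$, and its bounded derived category is $D^b_c(A)$. We put $D^b_c(X) = D^b_c(\ox)$. The summands of finite direct sums of copies of $G$ form the category $\add G$. Functors are additive but need not be $k$-linear.

\section{Weighted varieties and their orders} \label{sorders}

This section sets up the orders of \cite{IL} and \cite[Section~2]{Ch} in a form suited to Frobenius. A reader interested only in ordinary varieties may take $\Delta = 0$ and skip it.

By a \emph{weighted variety} we mean a normal variety $X$, together with distinct prime Cartier divisors $D_1,\ldots,D_r$ and integers $w_1,\ldots,w_r \geq 2$. We denote it by $(X,\Delta)$, where $\Delta = \sum_i (1-\frac{1}{w_i})D_i$. Consider the finite set of $\Q$-divisors
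$$ [0,\Delta] = \Big\{ \sum_i \tfrac{l_i}{w_i}D_i \ \Big|\ l_i \in \Z,\ 0 \leq l_i < w_i \Big\}. $$
All our matrices have rows and columns indexed by this set, and entries in the function field $k(X)$.

\begin{defn} \label{dorder}
The \emph{order associated to} $(X,\Delta)$ is the sheaf of matrices
$$ A = \big( \ox(\lfloor \alpha - \beta \rfloor) \big)_{\alpha,\beta \in [0,\Delta]}. $$
\end{defn}

This is a sheaf of algebras because $\lfloor \alpha-\beta \rfloor + \lfloor \beta-\gamma \rfloor \leq \lfloor \alpha-\gamma \rfloor$. If $X$ is smooth and projective and $\sum D_i$ has simple normal crossings, then $A$ is the standard Geigle-Lenzing order of \cite{Ch}. We will need one estimate.

\begin{lemma} \label{lround}
For $\alpha,\beta \in [0,\Delta]$ and any integer $q \geq 1$, we have
$$ 0 \leq \lfloor q\alpha \rfloor - \lfloor q\beta \rfloor - q\lfloor \alpha-\beta \rfloor \leq \lceil (q-1)\Delta \rceil + \lceil \Delta \rceil. $$
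\end{lemma}
\begin{proof}
Let $a,b,\delta$ be the coefficients of $D_i$ in $\alpha,\beta,\Delta$. The fractional part $t$ of $a-b$ is a multiple of $1/w_i$, so $0 \leq t \leq \delta$. The coefficient of $D_i$ in the middle term is $\lfloor qb+qt \rfloor - \lfloor qb \rfloor$. It lies between $0$ and $\lceil qt \rceil$, and $\lceil qt \rceil \leq \lceil (q-1)\delta \rceil + \lceil \delta \rceil$.
\end{proof}

\section{The dimension of a derived category} \label{sdim}

We next recall Rouquier's definition and the standard facts about it that we use. Let $G$ be an object of a triangulated category $\mathsf{T}$. Let $\langle G \rangle_1$ consist of the summands of finite direct sums of shifts of $G$. Inductively, let $\langle G \rangle_{m+1}$ consist of the summands of objects $M$ which fit in a triangle $M' \lm M \lm M'' \lm M'[1]$ with $M' \in \langle G \rangle_m$ and $M'' \in \langle G \rangle_1$.

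\begin{defn}
The \emph{dimension} $\dim \mathsf{T}$ is the least $m \geq 0$ such that $\mathsf{T} = \langle G \rangle_{m+1}$ for some object $G$.
\end{defn}

For example, if a module $M$ has a resolution $0 \lm G_m \lm \ldots \lm G_0 \lm M \lm 0$ with all $G_i \in \add G$, then $M \in \langle G \rangle_{m+1}$. We call this an \emph{$\add G$-resolution of length $m$}.

We say a triangulated functor $\Psi\colon \mathsf{S} \lm \mathsf{T}$ is \emph{dense} if every object of $\mathsf{T}$ is a direct summand of an object in its image. Since $\Psi\langle G \rangle_m \subseteq \langle \Psi G \rangle_m$, we have the following.

\begin{lemma} \label{ldense}
If $\Psi\colon \mathsf{S} \lm \mathsf{T}$ is dense and $\mathsf{S} = \langle G \rangle_m$, then $\mathsf{T} = \langle \Psi G \rangle_m$. In particular, $\dim \mathsf{T} \leq \dim \mathsf{S}$.
\end{lemma}

We will also use the fact that a bounded complex of coherent sheaves on an open subset $j\colon U \hookrightarrow X$ is the restriction of one on $X$. Indeed, one applies $j_*$ and then chooses coherent subsheaves term by term, starting from the lowest degree.

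\begin{prop} \label{pbasic}
\begin{enumerate}
\item $D^b_c(\PP^n) = \langle \calo \oplus \calo(-1) \oplus \ldots \oplus \calo(-n) \rangle_{n+1}$.
\item If $A$ is the order associated to a weighted variety $(X,\Delta)$, then $\dim D^b_c(A) \geq \dim X$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite{B}, the structure sheaf of the diagonal in $\PP^n \times \PP^n$ is resolved by
\begin{equation} \label{ebeilinson}
0 \lm \calo(-n) \boxtimes \Omega^n(n) \lm \ldots \lm \calo(-1) \boxtimes \Omega^1(1) \lm \calo \boxtimes \calo.
\end{equation}
Hence any $\caln \in D^b_c(\PP^n)$ is an iterated extension of the $n+1$ objects $\calo(-i)[i] \otimes_k \mathbf{R}\Gamma(\caln \otimes \Omega^i(i))$, which gives i).

On $U = X - \bigcup D_i$, the order $A$ is a full matrix algebra. Restriction and Morita equivalence give a dense functor $D^b_c(A) \lm D^b_c(U)$. Part ii) now follows from Rouquier's theorem that $\dim D^b_c(U) \geq \dim U$ for every reduced separated scheme $U$ of finite type over a field \cite[Section~7]{R}.
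\end{proof}

\section{The Noether different} \label{sdifferent}

If $\pi$ is finite and \'etale, then every sheaf $\cale$ is a direct summand of $\pi^*\pi_*\cale$. Here we record what remains of this when $\pi$ ramifies. For an effective Cartier divisor $D$, the \emph{canonical map} $\cale \lm \cale(D)$ is the one induced by $\calo \hookrightarrow \calo(D)$.

\begin{lemma} \label{ldifferent}
Let $\pi\colon Z \lm P$ be a finite morphism of varieties which is unramified at some point. Let $Y = Z \times_P Z$ and $\delta\colon Z \lm Y$ be the diagonal. There is an effective Cartier divisor $D$ on $Z$, principal if $Z$ is affine, with the following properties.
\begin{enumerate}
\item The inclusion $\delta_*\calo_Z(-D) \lm \delta_*\calo_Z$ factors $\calo_Y$-linearly through $\calo_Y$.
\item For $\cale \in \Coh Z$, the canonical map has a factorisation, natural in $\cale$,
$$ \cale \lm \pi^*\pi_*(\cale(D)) \lm \cale(D). $$
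\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal{J} \subseteq \calo_Y$ be the annihilator of the ideal of the diagonal. Being killed by that ideal, $\mathcal{J}$ is a coherent sheaf on $Z$. Restriction to the diagonal gives a map $\mathcal{J} \lm \calo_Z$, whose image is the \emph{Noether different}. On the non-empty open set where $\pi$ is unramified, $\delta$ is an open immersion, so this map is an isomorphism there.

Choose a line bundle $\calh$, trivial if $Z$ is affine, such that $\mathcal{J} \otimes \calh$ is globally generated. Some section of $\mathcal{J} \otimes \calh$ has non-zero image in $H^0(\calh)$. Let $D$ be the zero divisor of this image. The section is a map $\calo_Z(-D) \simeq \calh^{-1} \lm \mathcal{J}$ which lifts the inclusion in $\calo_Z$. This proves i).

Let $\mathrm{pr}_1,\mathrm{pr}_2\colon Y \lm Z$ be the projections. Since $\pi$ is affine, $\mathrm{pr}_{1*}\mathrm{pr}_2^* \simeq \pi^*\pi_*$. We obtain ii) on tensoring the factorisation in i) with $\mathrm{pr}_2^*(\cale(D))$ and applying $\mathrm{pr}_{1*}$.
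\end{proof}

None of the functors in ii) is derived. We apply them to complexes term by term, and this is why singularities will cause no difficulty.

\begin{prop} \label{pfactor}
Let $X \subseteq \PP^N$ be a locally closed Cohen-Macaulay subvariety of dimension $n$, and $\call = \ox(1)$. There exist a flat morphism $\pi\colon X \lm \PP^n$ with $\pi^*\calo(1) \simeq \call$, and an effective Cartier divisor $D$ on $X$, with the following property. For every bounded complex $\cale$ of coherent sheaves on $X$, there is a bounded complex $\caln$ of coherent sheaves on $\PP^n$ such that the canonical map factors into chain maps
$$ \cale \lm \pi^*\caln \lm \cale(D). $$
\end{prop}
\begin{proof}
Let $Z$ be the closure of $X$. Choose a linear subspace of codimension $n+1$ which misses both $Z$ and the embedded tangent space at some smooth point of $Z$. Projection from it is a finite morphism $\bar{\pi}\colon Z \lm \PP^n$, unramified at that point. Let $\bar{D}$ be the divisor given by Lemma~\ref{ldifferent}, and let $\pi, D$ be the restrictions to $X$. Then $\pi$ is flat, as it is a quasi-finite morphism from a Cohen-Macaulay variety to a smooth one of the same dimension.

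Given $\cale$, extend it to a bounded complex $\bar{\cale}$ of coherent sheaves on $Z$ and put $\caln = \bar{\pi}_*(\bar{\cale}(\bar{D}))$. By naturality, Lemma~\ref{ldifferent}ii) yields chain maps $\bar{\cale} \lm \bar{\pi}^*\caln \lm \bar{\cale}(\bar{D})$. Now restrict these to $X$.
\end{proof}

\section{Globally $F$-regular weighted varieties} \label{smain}

We come now to the splitting which removes the divisor $D$ from Proposition~\ref{pfactor}, and then to the proof of Theorem~\ref{tintro}.

\begin{defn} \label{dgfr}
\emph{(\cite[Definition~3.1]{SS})} Let $X$ be a normal variety and $\Delta$ an effective $\Q$-divisor. The pair $(X,\Delta)$ is \emph{globally $F$-regular} if, for every effective divisor $C$, there is some $q = p^e>1$ such that the natural map
$$ \ox \lm F^e_*\ox(\lceil (q-1)\Delta \rceil + C) $$
is a split injection of $\ox$-modules. We say $X$ is globally $F$-regular if $(X,0)$ is.
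\end{defn}

The condition is preserved on decreasing $\Delta$. For $X = \Spec R$ and $\Delta=0$, it says that $R$ is \emph{strongly $F$-regular}. The local rings of a globally $F$-regular variety are strongly $F$-regular, and hence Cohen-Macaulay (see \cite{HH}, \cite{SS}).

Let $(X,\Delta)$ be a weighted variety with associated order $A$. Given $q=p^e$, we introduce a vector bundle and its endomorphism order,
$$ \calq = \bigoplus_{\alpha \in [0,\Delta]} \ox(\lfloor q\alpha \rfloor), \qquad B = \send_X \calq = \big( \ox(\lfloor q\alpha \rfloor - \lfloor q\beta \rfloor) \big)_{\alpha,\beta}. $$
Raising all entries of a matrix to the $q$-th power is a ring homomorphism. By the first inequality of Lemma~\ref{lround}, it defines a homomorphism of $\ox$-algebras $A \lm F^e_*B$. When $\Delta=0$, this is just $\ox \lm F^e_*\ox$. The next result resembles the trace splitting in \cite{Ch}.

\begin{prop} \label{psplit}
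Suppose $(X,\Delta)$ is globally $F$-regular and $D$ is an effective Cartier divisor. Then for some $e$, the composite
$$ A \lm F^e_*B \lm F^e_*(B(D)) $$
is a split injection of $A$-bimodules.
\end{prop}
\begin{proof}
Apply Definition~\ref{dgfr} with $C = \lceil \Delta \rceil + D$, and put $C' = \lceil (q-1)\Delta \rceil + C$. At the generic point, the splitting is an additive map $\sigma\colon k(X) \lm k(X)$ such that
$$ \sigma(1) = 1, \qquad \sigma(g^qh) = g\,\sigma(h), \qquad \sigma(\ox(C')) \subseteq \ox. $$
Using local equations, we see that $\sigma(\ox(qE + C')) \subseteq \ox(E)$ for every Cartier divisor $E$. The second inequality of Lemma~\ref{lround} gives
$$ \lfloor q\alpha \rfloor - \lfloor q\beta \rfloor + D \leq q\lfloor \alpha-\beta \rfloor + C'. $$
Thus $\sigma$ carries each entry of $B(D)$ into the corresponding entry of $A$, and defines a map $F^e_*(B(D)) \lm A$. The identity $\sigma(g^qh) = g\,\sigma(h)$ shows that this is a bimodule map, and $\sigma(g^q) = g$ shows that it is a left inverse.
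\end{proof}

To pass between $A$-modules and sheaves on $X$ we use two functors. The first is the exact functor
$$ \Theta\colon \Coh X \lm A\mo, \qquad \Theta(\cale) = F^e_*(\calq \otimes_X \cale), $$
where $A$ acts through $F^e_*B$. For the second, note that $F^e_*$ identifies $\Coh X$ with the category of coherent $F^e_*\ox$-modules. We may therefore define $\Phi\colon A\mo \lm \Coh X$ by
$$ F^e_*\Phi(\calm) = F^e_*(\calq^{\vee}) \otimes_A \calm. $$
When $\Delta = 0$, these are $F^e_*$ and $F^{e*}$. Since $\calq \otimes_X \calq^{\vee} = B$, there are natural isomorphisms
\begin{equation} \label{ebimodule}
\Theta(\Phi(\calm)) \simeq F^e_*B \otimes_A \calm, \qquad \Theta(\Phi(\calm)(D)) \simeq F^e_*(B(D)) \otimes_A \calm.
\end{equation}
Under these, the canonical map $\Phi(\calm) \lm \Phi(\calm)(D)$ corresponds to the map induced by $B \hookrightarrow B(D)$.

\begin{thm} \label{tmain}
Let $(X,\Delta)$ be a globally $F$-regular weighted variety of dimension $n$ with associated order $A$, and let $\call$ be a very ample line bundle on $X$. Then for a suitable $e$,
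$$ D^b_c(A) = \langle G \rangle_{n+1}, \quad \text{where} \quad G = \bigoplus_{i=0}^n F^e_*(\calq \otimes_X \call^{-i}). $$
Consequently $\dim D^b_c(A) = n$.
\end{thm}
\begin{proof}
As $X$ is Cohen-Macaulay, we may choose $\pi$ and $D$ as in Proposition~\ref{pfactor}. Then choose $e$ as in Proposition~\ref{psplit}. Since $\pi$ is flat, the functor $\Psi = \Theta \circ \pi^*$ is exact, so it induces a triangulated functor $\Psi\colon D^b_c(\PP^n) \lm D^b_c(A)$ which is computed term by term.

We claim that $\Psi$ is dense. Let $\calm$ be a bounded complex of coherent $A$-modules, and let $\cale$ be the complex obtained by applying $\Phi$ to each term. Proposition~\ref{pfactor} factors the canonical map as $\cale \lm \pi^*\caln \lm \cale(D)$. Applying $\Theta$, and using (\ref{ebimodule}) and Proposition~\ref{psplit}, we obtain chain maps
$$ \calm \lm F^e_*B \otimes_A \calm \lm \Psi(\caln) \lm F^e_*(B(D)) \otimes_A \calm \lm \calm. $$
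The two middle maps compose to the one induced by $B \hookrightarrow B(D)$. The whole composite is therefore the identity, so $\calm$ is a direct summand of $\Psi(\caln)$ as claimed.

Now $G = \Psi(\bigoplus_{i=0}^n \calo(-i))$, so Lemma~\ref{ldense} and Proposition~\ref{pbasic}i) give $D^b_c(A) = \langle G \rangle_{n+1}$. Proposition~\ref{pbasic}ii) supplies the lower bound.
\end{proof}

For smooth projective varieties, the same construction gives a short resolution of the diagonal, up to a direct summand. In the toric case, a resolution of the diagonal of this length is constructed in \cite{HHL}.

\begin{cor} \label{cdiagonal}
Let $X$ be a smooth projective globally $F$-regular variety of dimension $n$, and $\delta\colon X \lm X \times X$ be the diagonal. Then $\delta_*\ox$ is a direct summand of a sheaf $\calk$ having a resolution
$$ 0 \lm \mathcal{U}_n \boxtimes \mathcal{V}_n \lm \ldots \lm \mathcal{U}_0 \boxtimes \mathcal{V}_0 \lm \calk \lm 0, $$
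where the $\mathcal{U}_i, \mathcal{V}_i$ are vector bundles on $X$.
\end{cor}
\begin{proof}
Keep $\pi,D,e$ as above. Here $\pi$ is finite and flat, and $D$ is the divisor of Lemma~\ref{ldifferent}. The pullback of (\ref{ebeilinson}) along $\pi \times \pi$ resolves $\calo_Y$, where $Y = X \times_{\PP^n} X$. Twist it by $\ox \boxtimes \ox(D)$ and push it forward by the morphism $F^e$ of $X \times X$. Since $k$ is perfect, this resolves $\calk = F^e_*(\calo_Y \otimes (\ox \boxtimes \ox(D)))$ by the box products of
$$ \mathcal{U}_i = F^e_*(\call^{-i}) \quad \text{and} \quad \mathcal{V}_i = F^e_*\big(\pi^*(\Omega^i(i))(D)\big). $$
These are locally free as $X$ is smooth. Lemma~\ref{ldifferent}i) factors $\delta_*F^e_*\ox \lm \delta_*F^e_*\ox(D)$ through $\calk$. Hence the split injection $\delta_*\ox \lm \delta_*F^e_*\ox(D)$ also factors through $\calk$.
\end{proof}

\section{Almost Fano weighted varieties and other examples} \label{sfano}

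We now relate Theorem~\ref{tmain} to the positivity condition of \cite{Ch}, and give some examples.

For the moment, let $(X,\Delta)$ be a weighted projective variety over $\mathbb{C}$. We say it is of \emph{Fano type} if there is a $\Q$-divisor $\Delta' \geq \Delta$ such that $(X,\Delta')$ is klt and $-(K_X+\Delta')$ is ample. This includes the \emph{almost Fano} weighted varieties of \cite{Ch}, for which $X$ is smooth, $\sum D_i$ has simple normal crossings and $-(K_X+\Delta)$ is big and nef. Indeed, Kodaira's lemma gives an effective divisor $E$ such that $\Delta' = \Delta + \varepsilon E$ works for small rational $\varepsilon>0$.

All these data are defined over some finitely generated subring $\Lambda \subset \mathbb{C}$. Fix a model over $\Lambda$. For a closed point $s \in \Spec \Lambda$, the \emph{reduction} $(X_s,\Delta_s)$ is the geometric fibre over $s$. After shrinking $\Spec \Lambda$, it is a weighted variety of positive characteristic, and we let $A_s$ be its order.

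\begin{cor} \label{cfano}
Let $(X,\Delta)$ be a complex weighted projective variety of Fano type. Then $\dim D^b_c(A_s) = \dim X$ for all closed points $s$ in a dense open subset of $\Spec \Lambda$.
\end{cor}
\begin{proof}
Schwede and Smith \cite[Theorem~5.1]{SS} prove that if $(X,\Delta')$ is projective and klt with $-(K_X+\Delta')$ ample, then $(X_s,\Delta'_s)$ is globally $F$-regular for all closed points $s$ in a dense open set. The same is then true of $(X_s,\Delta_s)$, so Theorem~\ref{tmain} applies.
\end{proof}

\begin{eg}
Weight $\PP^2$ on a smooth quartic $C$ with weight 2. This is Fano, so the corollary gives $\dim D^b_c(A_s) = 2$ for almost all $s$. There is no tilting bundle, since $K_0(A_s) \simeq K_0(\PP^2) \oplus K_0(C_s)$ is not finitely generated. Thus the rationality of the weighted curves, which appears in \cite[Conjecture~1.1]{Ch}, is not needed to control the Rouquier dimension.
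\end{eg}

We return to characteristic $p$.

\begin{eg}
Let $G$ be a connected reductive group and $P$ a parabolic subgroup. Every Schubert variety in $G/P$, including $G/P$ itself, is globally $F$-regular \cite{LRT}. Hence $\dim D^b_c(X) = \dim X$ for all these varieties, in every type and for every $p$.
\end{eg}

\begin{eg}
Let $X \subset \PP^{n+1}$ be defined by $f = x_0^d + \ldots + x_{n+1}^d$, where $2 \leq d \leq n+1$ and $p \equiv 1 \bmod d$. Put $S = k[x_0,\ldots,x_{n+1}]$ and $R = S/(f)$. The $S$-module $F_*S$ is free on the monomials with all exponents less than $p$. Let $\tau\colon F_*S \lm S$ be the coordinate of $(x_0 \cdots x_{n+1})^{p-1}$. The map
$$ g \mapsto \tau\big(f^{p-1}x_0^{p-2}(x_{d+1} \cdots x_{n+1})^{p-1}g\big) $$
preserves $(f)$, so it induces a map $F_*R \lm R$. It sends $x_0$ to a non-zero constant, because $(x_1 \cdots x_d)^{p-1}$ occurs in $f^{p-1}$. As $R[x_0^{-1}]$ is regular, this single splitting implies that $R$ is strongly $F$-regular \cite[Theorem~3.3]{HH}. Hence $X = \Proj R$ is globally $F$-regular \cite[Proposition~5.3]{SS} and $\dim D^b_c(X) = n$. For instance, Conjecture~\ref{corlov} holds for the Fermat quartic threefold in characteristic 5.
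\end{eg}

\section{Singularity categories} \label{ssg}

For reflexive modules, two of the cones used in Theorem~\ref{tmain} can be saved. This bounds the dimension of the \emph{singularity category} $D_{sg}(R)$, the quotient of $D^b_c(R)$ by the perfect complexes. By truncating a projective resolution, one sees that every object of $D_{sg}(R)$ is a shift of a finitely generated module, which may be taken to be a second syzygy. Over a normal domain, such a module is reflexive.

\begin{thm} \label{tsg}
Let $R$ be a strongly $F$-regular domain, finitely generated over $k$, of dimension $d \geq 2$. There is an $e$ such that every finitely generated reflexive $R$-module is a direct summand of a module with an $\add F^e_*R$-resolution of length $d-2$. In particular, $\dim D_{sg}(R) \leq d-2$.
\end{thm}
\begin{proof}
As $k$ is algebraically closed, there is a generically separable Noether normalisation $P = k[x_1,\ldots,x_d] \subseteq R$. The Cohen-Macaulay ring $R$ is flat over $P$. Lemma~\ref{ldifferent} gives a non-zero $c \in R$ such that, on any finitely generated $R$-module $E$, multiplication by $c$ factors through $R \otimes_P E$. Choose $e$ and an $R$-linear map $\sigma\colon F^e_*R \lm R$ with $\sigma(c) = 1$.

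Let $M$ be reflexive and let $E$ be the reflexive hull of $F^{e*}M$. Since $R$ is normal, $M$ is free in codimension one, so $F^{e*}M \lm E$ is an isomorphism in codimension one. As $M$ is reflexive, the map $\sigma \otimes 1\colon F^e_*F^{e*}M = F^e_*R \otimes_R M \lm M$ therefore extends to $F^e_*E$. The composite
$$ M \lm F^e_*E \xrightarrow{\ F^e_*c\ } F^e_*E \lm M $$
is the identity. Hence $M$ is a direct summand of $F^e_*(R \otimes_P E)$.

Now $E$ is torsion free and satisfies Serre's condition $S_2$ over $R$, and so over $P$. It is thus a reflexive $P$-module, hence a second syzygy, and has a resolution of length $d-2$ by finitely generated projective $P$-modules. Applying the exact functor $F^e_*(R \otimes_P -)$ gives the resolution we want.
\end{proof}

\noindent
\textbf{Remark} For $d=2$, the theorem says that all maximal Cohen-Macaulay modules lie in $\add F^e_*R$. It can thus be seen as a higher dimensional analogue of Herzog's theorem \cite{H} that quotient surface singularities have finite Cohen-Macaulay type.

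\section{Hypersurfaces of arbitrary degree} \label{shyp}

A hypersurface of large degree is not Frobenius split. In this last section we use the Frobenius of the ambient space instead. The effect is to compare the hypersurface with a thickened hyperplane.

Let $P = k[x_1,\ldots,x_m,y]$ and $P_q = P/(y^q)$. In graded statements, we give the $x_i$ degree 1 and $y$ some degree $d \geq 1$, and we allow degree shifts of $G$ in $\add G$. The next lemma says that a tensor factor of finite representation type does not lengthen resolutions. A related idea is applied to sums of simple singularities in \cite{BFK2}.

\begin{lemma} \label{lthick}
Let $G = \bigoplus_{a=1}^q P/(y^a)$. Every finitely generated $P_q$-module $L$ has an $\add G$-resolution of length $m$. The same holds for graded modules.
\end{lemma}
\begin{proof}
Put $C = k[x_1,\ldots,x_m]$ and $N = \bigoplus_{a=1}^q k[y]/(y^a)$, so $G = C \otimes_k N$. Let $\Gamma_0 = \End_{k[y]} N$. Then $\Gamma = \End_P G = C \otimes_k \Gamma_0$ is noetherian, and
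$$ H = \Hom_P(G,L) = \Hom_{k[y]}(N,L) $$
is a finitely generated right $\Gamma$-module. Every $k[y]/(y^q)$-module is a direct sum of cyclic modules, so $H$ is projective over $\Gamma_0$.

Tensor the Koszul resolution of the $C$-bimodule $C$ with $H$ over $C$. This gives a resolution of $H$ of length $m$ by direct sums of the projective $\Gamma$-module $C \otimes_k H$. As $\Gamma$ is noetherian, $H$ also has a resolution of length $m$ by finitely generated projectives, which can be chosen to be graded if $L$ is.

Let $\epsilon \in \Gamma$ be the idempotent of the summand $P_q$ of $G$. Right multiplication by $\epsilon$ is an exact functor to $P_q$-modules, taking $H$ to $L$ and $\Gamma$ to $G$. It turns the last resolution into the one required.
\end{proof}

Now let $f$ be a square-free polynomial of degree $d \geq 1$ in $S = k[x_1,\ldots,x_m,z]$, and let $R = S/(f)$. Since $f$ is not a $p$-th power, we may assume after a general linear change of coordinates and rescaling that $f$ is monic in $z$ and that $c = \partial f/\partial z$ is non-zero. We make $S$ a $P$-algebra by $y \mapsto f$. Then $S = P[z]/(f-y)$ is free of finite rank over $P$.

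Fix $q = p^e > m+d$. If $L$ is a $P_q$-module, then $f^q$ kills $S \otimes_P L$. We thus have an exact functor
$$ \Psi\colon P_q\mo \lm R\mo, \qquad \Psi(L) = F^e_*(S \otimes_P L). $$
If $f$ is homogeneous, there is also an exact functor between the categories of finitely generated graded modules,
$$ \Psi^{gr}\colon \gr P_q \lm \gr R, \qquad \Psi^{gr}(L)_j = (S \otimes_P L)_{qj}. $$

\begin{lemma} \label{ltransfer}
Every bounded complex $M$ in $R\mo$ is a direct summand of $\Psi(L)$, for a complex $L$ in $P_q\mo$ living in the same cohomological degrees. If $f$ is homogeneous, the same holds for $\Psi^{gr}$.
\end{lemma}
\begin{proof}
It suffices to construct such a splitting naturally for modules $M$. Let $E = F^{e*}M$ be the Frobenius pullback of $M$ as an $S$-module. It is killed by $f^q$, so restricts to a finitely generated $P_q$-module.

Write $z_1 = z \otimes 1$ and $z_2 = 1 \otimes z$, and let $\theta \in S \otimes_P S$ be the image of the polynomial
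$$ \frac{f(x,z_1) - f(x,z_2)}{z_1 - z_2}. $$
We have $(z_1 - z_2)\theta = 0$, and multiplication sends $\theta$ to $c$. Hence $v \mapsto \theta(1 \otimes v)$ is an $S$-linear map $E \lm S \otimes_P E$, whose composite with the action map $S \otimes_P E \lm E$ is multiplication by $c$.

The module $F^e_*S$ is free on the monomials with all exponents less than $q$, and $c$ is a non-zero $k$-linear combination of these. Rescaling the coordinate of a monomial occurring in $c$, we get an $S$-linear map $\sigma\colon F^e_*S \lm S$ with $\sigma(c) = 1$. Since $F^e_*E = F^e_*S \otimes_S M$, we obtain natural maps
$$ M \lm F^e_*E \lm F^e_*(S \otimes_P E) \lm F^e_*E \xrightarrow{\ \sigma \otimes 1\ } M $$
whose composite is the identity. So we may take $L = E$.

In the graded case, we grade $E$ by $\deg(s \otimes v) = \deg s + q\deg v$. Both $\theta$ and $c$ have degree $d-1$. The maps above send $M_j$ successively into $E_{qj}$, $(S \otimes_P E)_{qj+d-1}$, $E_{qj+d-1}$ and $M_j$. So we may take $L = E(d-1)$.
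\end{proof}

For a graded ring $\Lambda$, let $D^{gr}_{sg}(\Lambda)$ be its graded singularity category, and $\qgr \Lambda$ the quotient of $\gr \Lambda$ by the modules of finite length. Suppose $\Lambda$ is a graded hypersurface of degree $h$, in variables whose positive degrees sum to $h+a$. We need two facts from \cite{O2}.
\begin{enumerate}
\item[a)] $D^{gr}_{sg}(\Lambda)$ is a category of graded matrix factorisations, so $M(h) \simeq M[2]$ for every object $M$.
\item[b)] If $a \leq 0$, then $D^{gr}_{sg}(\Lambda)$ has a semi-orthogonal decomposition whose components are $D^b(\qgr \Lambda)$ and $-a$ exceptional objects. In particular, there is a dense functor $D^{gr}_{sg}(\Lambda) \lm D^b(\qgr \Lambda)$.
\end{enumerate}

\begin{thm} \label{thyp}
Let $R = S/(f)$ be a reduced hypersurface of dimension $m\geq 1$ as above.
\begin{enumerate}
\item We have $\dim D_{sg}(R) \leq m$.
\item Suppose $f$ is homogeneous. Let $X = \Proj R$, which has dimension $n = m-1$. Then $n \leq \dim D^b_c(X) \leq n+1$.
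\end{enumerate}
\end{thm}
\begin{proof}
By Lemmas~\ref{lthick} and \ref{ltransfer}, every finitely generated $R$-module is a direct summand of one with an $\add \Psi(G)$-resolution of length $m$. Every object of $D_{sg}(R)$ is a shift of a module, so $D_{sg}(R) = \langle \Psi(G) \rangle_{m+1}$. This proves i).

For ii), we first apply a) to $P_q$. It shows that in $D^{gr}_{sg}(P_q)$, all degree shifts of $G$ lie in $\langle G' \rangle_1$, where $G' = \bigoplus_{j=0}^{qd-1} G(j)$. Every object of $D^{gr}_{sg}(P_q)$ is a shift of a graded module, so Lemma~\ref{lthick} gives $\dim D^{gr}_{sg}(P_q) \leq m$. For $P_q$ we have $a = m + d - qd < 0$. Hence b) and Lemma~\ref{ldense} give $\dim D^b(\qgr P_q) \leq m$.

The exact functor $\Psi^{gr}$ preserves modules of finite length, so it induces
$$ D^b(\qgr P_q) \lm D^b(\qgr R) = D^b_c(X). $$
Every object of $D^b_c(X)$ is represented by a bounded complex in $\gr R$, so this functor is dense by Lemma~\ref{ltransfer}. Therefore $\dim D^b_c(X) \leq m = n+1$. As $X$ is reduced, the lower bound is Rouquier's theorem quoted in the proof of Proposition~\ref{pbasic}.
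\end{proof}

\begin{eg}
In every positive characteristic, the derived category of a smooth quartic surface has dimension 2 or 3, and that of a smooth quintic threefold has dimension 3 or 4. Rouquier's upper bounds for these are 4 and 6.
\end{eg}

\end{document}
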